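\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\MSD}{\operatorname{MSD}}

\begin{document}
\title{Weakly coupled tent maps violate the law of large numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kaneko's system of $N$ globally coupled mixing tent maps, and its self-consistent transfer operator, at arbitrarily weak coupling $\varepsilon$. On an open set of parameters accumulating at every uncoupled mixing tent map, the variance of the mean field under the absolutely continuous invariant measure stays bounded away from zero as $N\to\infty$. For almost every slope and every small coupling, this variance is at least $c/\log N$. For the same parameters, the unique stationary density of the infinite system is unstable, and a generic initial density produces permanent oscillations of size $\exp(-\varepsilon^{-2+o(1)})$. This is the exponent predicted by Ershov and Potapov in 1995.
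\end{abstract}
\maketitle

\section{Introduction}

Kaneko's globally coupled map is the system
\begin{equation}\label{model}
x_i(t+1)=(1-\varepsilon)f(x_i(t))+\varepsilon h_N(t),\qquad h_N(t)=\frac1N\sum_{j=1}^Nf(x_j(t))
\end{equation}
on $[-1,1]^N$. We take the tent map $f(x)=1-a|x|$, $a\le2$, and use the parameters
\[
s=(1-\varepsilon)a\quad\text{(the slope)},\qquad \kappa=\varepsilon a\quad\text{(the coupling)}.
\]
Throughout, $\sqrt2<s<2$, so that a single site is mixing, and $\kappa>0$ is small. Define the mean square deviation
\[
\MSD_N=\inf_\mu\Var_\mu(h_N),
\]
where $\mu$ runs over the absolutely continuous invariant probability measures of \eqref{model}.

The infinite system is described by the \emph{self-consistent transfer operator}. It sends a density $g_t$ to its push-forward $g_{t+1}$ under $(1-\varepsilon)f+\varepsilon h(t)$, where $h(t)=\int fg_t$. It has exactly one fixed density, whose mean field we call $h_*$.

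\subsection*{Previous work}
One would expect weakly coupled mixing maps to be nearly independent, so that $\MSD_N=O(1/N)$. Kaneko \cite{Ka} observed numerically, for quadratic maps, that the variance does not tend to zero, and called this a \emph{violation of the law of large numbers}. Pikovsky and Kurths \cite{PK} attributed it to non-stationary behaviour of the infinite system. Ershov and Potapov \cite{EP} argued non-rigorously that tent maps show the effect at every $\varepsilon>0$, with fluctuations of size $e^{-C/\varepsilon^2}$. Chawanya and Morita \cite{CM} found exceptional parameters, and simulations of Nakagawa and Komatsu \cite{NK} suggest that the effect is nevertheless generic.

The rigorous results on weakly coupled mixing maps go in the opposite direction. Keller proved that each finite system of tent maps is mixing \cite{K97}. In \cite{K00} he gave the violation a precise meaning: the invariant measures of the finite systems accumulate on a nontrivial mixture of product measures. He proved that this does \emph{not} happen for smooth expanding maps, extending \cite{J}, nor for tent maps whose critical orbit hits a fixed point. Exponential convergence to a unique equilibrium is known for smooth expanding maps \cite{K00,ST}, for Anosov maps \cite{BLS}, and in Galatolo's general framework \cite{G}. Uniform-in-time propagation of chaos for smooth, strongly expanding maps is proved in \cite{ETT}.

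Bifurcations have been established at strong coupling \cite{BKZ,BL}, and non-uniqueness for a self-consistent system not arising from coupled maps \cite{Se}. Even in the model of \cite{BKZ}, the authors could not exclude that the finite systems concentrate on the unstable state. For tent maps they wrote that a rigorous treatment explaining the observed effects ``does not seem to be in sight''. To my knowledge, no violation has been proved for weakly coupled mixing maps.

\subsection*{Results}

\begin{main}[Violation of the law of large numbers]\label{A}
There is an open set $\mathcal O$ of parameters $(s,\kappa)$, containing a segment $\{s\}\times(0,\kappa(s))$ for each $s$ in a dense subset of $(\sqrt2,2)$, on which
\[
\liminf_{N\to\infty}\MSD_N>0 .
\]
\end{main}

In particular, for a residual set of slopes the law fails on intervals of couplings accumulating at $0$. For permutation-invariant measures, $\Var(h_N)=\operatorname{Cov}(f(x_1),f(x_2))+O(1/N)$. So on $\mathcal O$ every weak limit of such measures is a nontrivial mixture in Keller's sense.

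\begin{main}[Anomalous fluctuations for almost every slope]\label{B}
For Lebesgue almost every $s\in(\sqrt2,2)$ and every sufficiently small $\kappa>0$,
\[
\liminf_{N\to\infty}\ (\log N)\,\MSD_N>0 .
\]
\end{main}

\begin{main}[The Ershov--Potapov exponent]\label{C}
For almost every $s\in(\sqrt2,2)$, every $\eta>0$ and every sufficiently small $\kappa>0$, the infinite system satisfies
\[
\exp(-\kappa^{-2-\eta})\ \le\ \limsup_{t\to\infty}|h(t)-h_*|\ \le\ \exp(-\kappa^{-2+\eta}).
\]
The upper bound holds for every initial density. The lower bound holds for an $L^1$-residual set of initial densities. In particular, the stationary density is Lyapunov unstable and its basin is meagre.
\end{main}

Some slopes must be excluded, by \cite{K00}. Theorem \ref{C} also marks a limit of the theory in \cite{G}. Our operators satisfy a uniform Lasota--Yorke inequality, mix uniformly, and depend Lipschitz continuously on the state as maps $BV\to L^1$. The fixed point is unique. Convergence to equilibrium still fails at every small coupling.

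I do not prove that $\MSD_N$ stays bounded below for almost every parameter. Theorem \ref{B} misses this by a logarithm.

\subsection*{Method}
The invariant density of a tent map has jumps along the critical orbit. They make the system remember a perturbation of size $\delta$ for a time of order $\log(1/\delta)$. This mechanism goes back to the heuristic analyses in \cite{EP,CM}, and Section \ref{sec:driven} makes it precise. The linearised feedback is a susceptibility function, which typically has a natural boundary on the unit circle \cite{BMS}. Section \ref{sec:param} shows that it typically produces an unstable eigenvalue at every small coupling. Section \ref{sec:inf} deduces Theorem \ref{C}.

The finite system is deterministic, and its sites are not independent under the invariant measure. In Section \ref{sec:fin} we find many bounded groups of sites that can be resampled without changing the recent history of the mean field. They supply independent noise, which excites the unstable mode. Section \ref{sec:trap} shows that for suitable parameters the mean field cannot return once it has escaped.

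\section{Driven tent maps}\label{sec:driven}

Fix a compact interval $\Sigma\subset(\sqrt2,2)$ and let $s\in\Sigma$. Put $T(y)=1-s|y|$ and $c_k=T^k(0)$. We add a subscript $s$ when needed. Classically, $T$ is topologically exact on its core $[1-s,1]$ and has a unique invariant density $\rho$, which is mixing and of bounded variation. By exactness, $\rho$ is bounded below on the core by some $\rho_{\min}>0$. The orbit of period two is $p_\pm=(1\pm s)/(1+s^2)$. Put
\[
m_s=\int|y|\rho(y)\,dy,\qquad \varphi(y)=|y|-m_s .
\]
In the variable $y=(1+\kappa m_s)x$, which ranges over $X=[-1-\kappa m_s,1+\kappa m_s]$, the system reads
\begin{equation}\label{model2}
y_i(t+1)=T(y_i(t))+u_t,\qquad u_t=-\frac\kappa N\sum_j\varphi(y_j(t)).
\end{equation}
In the infinite system $u_t=-\kappa\int\varphi g_t$. In both cases $|u_t|\le\kappa$.

For constant $u$, the invariant density of $T+u$ is $\rho$ dilated by $1+u$, and it gives $\varphi$ the mean $m_su$. A stationary density therefore has $u=-\kappa m_su$, so it equals $\rho$. Moreover $h-h_*=u/(\varepsilon(1+\kappa m_s))$, so it suffices to study $u$.

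Fix $I=[-b,b]$ with $1<b\le2$ and $(s-1)b<1$ on $\Sigma$. A \emph{drive} is a sequence $u=(u_t)$ with $|u_t|\le\bar u$. Here $\bar u$ is a small constant, so that $T+u_t$ maps $I$ into $I$. We always take $\kappa$ so small that $X\subset I$, $2\kappa\le\bar u$ and $s+\kappa\le 2$. Write
\[
T^u_{j,t}=(T+u_{t-1})\circ\dots\circ(T+u_j).
\]
A \emph{lap} is a maximal interval on which such a map is affine. Let $P$, $P_v$ and $P^u_{j,t}$ be the transfer operators of $T$, $T+v$ and $T^u_{j,t}$. For $g$ supported in $I$, let $\|g\|_V$ be its variation on $\R$.

Constants $c,C$ may change from line to line. Outside Section \ref{sec:fin} they do not depend on $\kappa$.

\begin{lemma}\label{LY}
If $\bar u$ is small, there are $C$ and $\theta\in(2^{-1/2},1)$, depending only on $\Sigma$, such that for all drives
\begin{enumerate}
\item[(a)] $\|P^u_{0,n}g\|_V\le C\theta^n\|g\|_V+C\|g\|_1$;
\item[(b)] $\|P^u_{0,n}g\|_V\le C\theta^n\|g\|_V$ if $\int g=0$;
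\item[(c)] $\|(P_{s,v}-P_{s',v'})g\|_1\le C(|s-s'|+|v-v'|)\|g\|_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is standard; see \cite{KL} and \cite[\S4]{G}. Two consecutive maps compose to a map with slopes $\pm s^2$, where $s^2>2$, and with laps of length bounded below. This gives (a). Part (c) follows from $P_vg(y)=s^{-1}\sum_\pm g(\pm(1+v-y)/s)\mathbf 1_{y\le1+v}$.

For fixed $s$ and zero drive, (b) is the spectral gap of $T$, since $I$ enters the core in bounded time. For nearby slopes and small drives, (a) and (c) then show that all compositions of some fixed length halve the norm of functions with zero integral. Compactness of $\Sigma$ finishes the proof.
\end{proof}

Call a probability density \emph{regular} if $\|g\|_V\le2C$, with $C$ as in (a). Every $BV$ density is regular after $O(1+\log^+\|g\|_V)$ steps. Applying (c) to the last $O(\log(1/\delta))$ steps and then (b), we obtain
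\begin{equation}\label{close}
\|P^u_{0,n}g-\rho\|_1\le C(\theta^n+\delta^{1/2})\qquad\text{if $g$ is regular and }|u_0|,\dots,|u_{n-1}|\le\delta .
\end{equation}
In the same way, uniformly in $n\ge 0$ and in the drive,
\begin{equation}\label{holder}
\|P^u_{s;0,n}\rho_s-P^u_{s';0,n}\rho_{s'}\|_1\le C|s-s'|^{1/2}.
\end{equation}

\subsection{Response}
We write $dg$ for the distributional derivative of $g$. Define
\[
a_n=-\int\varphi\circ T^{n-1}\,d\rho,\qquad \Psi(z)=\sum_{n\ge1}a_nz^n,\qquad D(z)=1+\kappa\Psi(z).
\]
The $a_n$ are uniformly bounded. Each is continuous in $s$, because $\rho_s$ is bounded in $BV$ and continuous in $L^1$.

\begin{lemma}\label{jumps}
Suppose $0$ is not periodic. Then $d\rho=\sum_{k\ge1}\gamma_k\delta_{c_k}$, where $\gamma_k=\gamma_1/(T^{k-1})'(1)$ and $\gamma_1<0$. Hence
\begin{equation}\label{an}
a_n=-\sum_k\gamma_k\varphi(c_{n+k-1}).
\end{equation}
Moreover $\sum_k\gamma_k=0$ and $\Theta:=\sum_k(-1)^k\gamma_k\ne0$.
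\end{lemma}

\begin{proof}
For $g\in BV$,
\[
d(Pg)=T_*\big(\mathbf 1_{y\neq0}\,dg/T'\big)-s^{-1}\big(g(0+)+g(0-)\big)\delta_1 .
\]
The first term is a contraction of the measure $dg$. Iterating gives the well-known formula for $d\rho$. Compact support gives $\sum\gamma_k=0$.

If $\Theta=0$, there is $\psi$ supported in the core with $d\psi=\sum(-1)^k\gamma_k\delta_{c_k}$. It is nonzero, since it jumps at $1$. The measure $d(P\psi+\psi)$ is a multiple of $\delta_1$ and has total mass zero. Hence $P\psi=-\psi$ and $\int\psi=0$, contradicting Lemma \ref{LY}(b).
\end{proof}

\begin{lemma}\label{resp}
Let $g$ be regular, let $u,v$ be drives, and put $g_j=P^v_{0,j}g$. Then
\[
\int\varphi\,(P^u_{0,t}-P^v_{0,t})g=\sum_{0\le j<t}K_{t,j}(u_j-v_j),
\]
where $|K_{t,j}|\le C$ and
\[
|K_{t,j}-a_{t-j}|\le Cs^{t-j}\Big(\|g_j-\rho\|_1+\max_{j\le i<t}(|u_i|+|v_i|)\Big).
\]
The constant depends only on $\Sigma$.
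\end{lemma}

\begin{proof}
Write $P^u_{0,t}-P^v_{0,t}=\sum_jP^u_{j+1,t}(P_{u_j}-P_{v_j})P^v_{0,j}$. Since $P_\xi g_j$ is the translate of $Pg_j$ by $\xi$, the identity holds with $K_{t,j}$ equal to the average of
\[
-\int\varphi\big(T^u_{j+1,t}(y+\xi)\big)\,d(Pg_j)(y)
\]
over $\xi$ between $v_j$ and $u_j$. This is bounded. Replacing the integrand by $\varphi\circ T^{t-j-1}$ costs at most $Cs^{t-j}\max(|u_i|+|v_i|)$. Replacing $Pg_j$ by $\rho$ then costs at most $s^{t-j}\|g_j-\rho\|_1$, by integration by parts.
\end{proof}

\begin{lemma}[Logarithmic memory]\label{memory}
Suppose $\inf_kk^2|c_k|>0$. There are integers $B,C$ such that the following holds for all large integers $L$. If $g$ is regular, $t\ge BL$, and $|u_j|\le\delta:=s^{-L}$ for $t-BL\le j<t$, then
\[
\Big|\int\varphi\,P^u_{0,t}g-\sum_{n=1}^La_nu_{t-n}\Big|\le C\delta\log L .
\]
\end{lemma}

\begin{proof}
Choose $B$ with $\theta^B\le1/s$. At a cost of $C\delta$, we may replace the density at time $t-BL$ by $\rho$. Telescoping as above, with $v=0$, the integral becomes $\sum_{n=1}^{BL}R_n$, where
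\[
R_n=\int\varphi\,P^u_{j+1,t}\big(\rho(\cdot-u_j)-\rho\big),\qquad j=t-n .
\]
By Lemma \ref{resp}, $|R_n|\le C\delta$ and $|R_n-a_nu_{t-n}|\le C\delta^2s^n$. The total error from $n\le L$ is thus $O(\delta)$.

Now let $n>L$. By Lemma \ref{jumps}, $\rho(\cdot-u_j)-\rho=\pm\sum_k\gamma_k\mathbf 1_{J_k}$, where $J_k$ has endpoints $c_k$ and $c_k+u_j$. The terms with $k>2L$ have total $L^1$ norm $O(\delta^3)$.

Let $L'=L-\lceil C'\log L\rceil$. After $i\le L'$ steps, the image of $J_k$ lies within $C\delta s^i$ of $c_{k+i}$. If $C'$ is large and $k\le2L$, this image avoids $0$. So $J_k$ is not folded during these steps, and its indicator is mapped to $s^{-L'}$ times the indicator of an interval.

After $L'$ steps, our function of zero integral is therefore the sum of a function of variation at most $Cs^{-L'}\le\delta L^{C}$ and a function of $L^1$ norm $O(\delta^3)$. Lemma \ref{LY}(b) gives
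\[
|R_n|\le C\delta\min(1,L^C\theta^{n-L})+C\delta^3 .
\]
Summing over $L<n\le BL$ proves the lemma.
\end{proof}

\begin{lemma}[Covering]\label{cover}
For each $s$ there are a closed interval $U$ in the core and constants $k_1,c,C>0$ with the following property. Let $J\subset I$ be an interval, let $n\ge k_1+C\log(8/|J|)$, and let $u$ be a drive with $|u_t|\le c$ for $n-k_1\le t<n$. Then the subintervals of $J$ that $T^u_{0,n}$ maps affinely onto $U$ have total length at least $c|J|$.
\end{lemma}

\begin{proof}
Give each lap of $T^u_{0,t}|_J$ the weight $s^{-t}/|J|$. The density $g_t=P^u_{0,t}\mathbf 1_J/|J|$ is the weighted sum of the indicators of the images of the laps. So the laps cut at time $t$ have total weight at most $\|g_t\|_\infty\le C(1+\theta^t/|J|)$.

Call a lap at time $n$ \emph{old} if one of its endpoints is an endpoint of $J$ or was created before time $n-k_0$. The old laps have total weight at most
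\[
2s^{-n}/|J|+C\sum_{t<n-k_0}s^{t-n}(1+\theta^t/|J|)\le C(s^{-k_0}+\theta^n/|J|).
\]
This is at most $\rho_{\min}/4$ for suitable $k_0$ and $C$.

Choose $U$ disjoint from $c_1,\dots,c_{k_0}$. If $k_1\ge k_0$ and $c$ is small, the image of a lap that is not old has no endpoint in $U$. It therefore covers $U$ or misses it. By \eqref{close}, $\int_Ug_n\ge\rho_{\min}|U|/2$ if $k_1$ is large and $c$ is small. The old laps contribute at most $\rho_{\min}|U|/4$ to this integral.
\end{proof}

\subsection{Escape levels}
Put $E_{t,j}=K_{t,j}-a_{t-j}$. Suppose both drives in Lemma \ref{resp} are bounded by $\delta$, and $g$ arose from a regular density under a sufficiently long drive bounded by $\delta$. Then \eqref{close} gives
\begin{equation}\label{Ebound}
|E_{t,j}|\le C_1\min(1,2^{t-j}\delta^{1/2}),
\end{equation}
with a constant $C_1=C_1(\Sigma)$ that we now fix.

For a sequence $w=(w_t)_{t\ge0}$, put $\hat w(z)=\sum w_tz^t$ and $\|w\|_r=\sum|w_t|r^t$. If $D$ has no zero on $|z|=r$, expand $1/D=\sum_{n\in\mathbb Z}d_nz^n$ on that circle and put $W=\sum|d_n|r^n$.

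\begin{definition}
A number $\delta>0$ is an \emph{escape level} for $(s,\kappa)$ if there are $z_0$ and $r$ with $0.9<|z_0|<r<1$ such that $D(z_0)=0$, $D$ has no zero on $|z|=r$, and
\[
\vartheta:=\kappa W C_1\sum_{n\ge1}r^n\min(1,2^n\delta^{1/2})<\tfrac12 .
\]
\end{definition}

Since $D$ depends continuously on $(s,\kappa)$, locally uniformly in the disc, this is an open condition on $(s,\kappa)$. The inequality $\min(1,x)\le x^{(1-r)/2}$ gives
\begin{equation}\label{vartheta}
\vartheta\le C\kappa W\,\frac{\delta^{(1-r)/4}}{1-r}.
\end{equation}
The next lemma is a form of Perron's weighted-space argument.

\begin{lemma}\label{cone}
Let $\delta$ be an escape level and assume \eqref{Ebound}. If a bounded sequence $w$ satisfies $w_t+\kappa\sum_{j<t}K_{t,j}w_j=q_t$ for $t\ge0$, then
\[
\|w\|_r\le2W\|q\|_r,\qquad \hat q(z_0)=\kappa\,\widehat{Ew}(z_0),\qquad \kappa\|Ew\|_r\le2\vartheta\|q\|_r .
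\]
\end{lemma}

\begin{proof}
We have $D\hat w=\hat q-\kappa\widehat{Ew}$ on $|z|\le r$, and $\kappa W\|Ew\|_r\le\vartheta\|w\|_r$. Dividing by $D$ on the circle gives $\|w\|_r\le W\|q\|_r+\vartheta\|w\|_r$. This proves both inequalities. Evaluation at $z_0$ proves the identity.
\end{proof}

\section{Almost every slope is linearly unstable}\label{sec:param}

\begin{proposition}\label{typical}
For almost every $s\in\Sigma$ and every small $\eta>0$:
\begin{enumerate}
\item[(i)] $\inf_kk^2|c_k|>0$.
\item[(ii)] $|\sum_{n\le L}a_nz^n|\le CL^{1/2+\eta}$ for all $L$ and all $|z|=1$.
\item[(iii)] For all small $\kappa>0$, the number $\exp(-\kappa^{-2-5\eta})$ is an escape level. One can take $z_0$ real with $\kappa^{2+\eta}\le1+z_0\le\kappa^{2-\eta}$, and $\vartheta\le\exp(-\kappa^{-\eta})$.
\end{enumerate}
\end{proposition}

We compare the critical orbit at a random slope with a random orbit at a fixed slope, in the spirit of \cite{Br,Sch}.

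\subsection{Equidistribution in the parameter}
The functions $c_n(s)$ are continuous and piecewise polynomial. From $c_{n+1}=1-s|c_n|$ and $|c_n|\le1$ we get $|c_n'|\le Cs^n$, $|c_n''|\le Cns^n$, and
\[
|c_{n+1}'|-\tfrac1{s-1}\ge s\big(|c_n'|-\tfrac1{s-1}\big).
\]
For $s\ge1.6$ we have $|c_3'|=2s-1>\frac1{s-1}+\frac12$. For $\sqrt2\le s\le1.6$ we have $c_5=1-s+s^2+s^3-s^4$ and $|c_5'|>3>\frac1{s-1}+\frac12$. Hence $|c_n'|\ge cs^n$ for $n\ge5$.

Let $J\subset\Sigma$ be an interval with right endpoint $\bar s$. Let $N_n$ be the number of pieces into which the zeros of $c_1,\dots,c_{n-1}$ cut $J$. For $n\ge5$, $c_n$ is monotone on each piece, and each piece splits into at most four in the next two steps. If its image under $c_n$ is shorter than $1/4$, it splits into at most two, because $|c_n|\le1/4$ implies $c_{n+1}>0$. At most $C\bar s^n|J|$ pieces have a longer image. Thus $N_{n+2}\le2N_n+C\bar s^n|J|$, and
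\begin{equation}\label{laps}
N_n\le C(2^{n/2}+\bar s^n|J|).
\end{equation}

\begin{lemma}\label{equi}
There are $C,\beta>0$ with the following property. For integers $1\le q\le m/4$, all of $\Sigma$ except a set of measure at most $Ce^{-\beta q}$ can be partitioned into intervals $J$ such that, for every $s_J\in J$, we have $|J|\le s_J^{\,q-m}$ and
\[
\Big|\frac1{|J|}\int_JG(c_m(s))\,ds-\int G\rho_{s_J}\Big|\le Ce^{-\beta q}\|G\|_{\rm Lip}
\]
for all Lipschitz $G$. The norm includes the supremum norm.
\end{lemma}

\begin{proof}
We may assume $q$ is large. Put $n=m-q$ and $\ell=\theta^{q/2}$. Cut $\Sigma$ into $n$ equal blocks. On a block with right endpoint $\bar s$, $s^n$ is comparable to $\bar s^n$. Cut the block into equal intervals $J$ of length between $\ell\bar s^{-n}/2$ and $\ell\bar s^{-n}$. Discard those containing a zero of $c_1,\dots,c_{n-1}$. By \eqref{laps}, they form a fraction $O(\ell)$ of the block.

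On a remaining interval, $c_n$ is within $Cn\bar s^{-n}$ of its affine interpolant, whose image has length at least $c\ell$. Also $|c_m(s)-T_{s_J}^q(c_n(s))|\le C2^q|J|$. By Lemma \ref{LY}(b), the error in the statement is at most $C(\theta^q/\ell+n2^q\bar s^{-n})\|G\|_{\rm Lip}$. Since $n\ge3q$ and $\bar s>\sqrt2$, this suffices.
\end{proof}

Let $\E_s$ denote expectation with respect to $\rho_s$. Put $\xi_m=\varphi_s\circ T_s^m$, a centred stationary process, and $b_m(s)=\varphi_s(c_m(s))$. By Lemma \ref{LY}, a mixed moment of the $\xi_m$ of fixed order factorises across any time gap $d$, with error $O(\theta^d)$.

\begin{lemma}\label{moments}
For each $p$ and each H\"older function $w$ on $\Sigma$ there are $C,\beta>0$ such that, for $m_1\le\dots\le m_p$,
\[
\Big|\int_\Sigma w(s)\big(b_{m_1}\cdots b_{m_p}-\E_s[\xi_{m_1}\cdots\xi_{m_p}]\big)\,ds\Big|\le Ce^{-\beta m_1}.
\]
\end{lemma}

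\begin{proof}
Let $K$ be a large constant. One of the $p$ ranges $(m_1K^{-i-1},m_1K^{-i}]$, $0\le i<p$, contains none of the $p-1$ gaps between consecutive times. Call it $(d,Kd]$. The times then split into clusters of diameter at most $pd$, at distance at least $Kd$ from each other and from $0$.

If the last cluster starts at $m$, its factors have the form $G(s,c_m(s))$. The function $G$ is bounded, Lipschitz in its second variable and $\frac12$-H\"older in its first, with constants $C2^{pd}$. By \eqref{holder}, $\bar G(s)=\int G(s,y)\rho_s(y)\,dy$ satisfies the same H\"older bound.

Apply Lemma \ref{equi} with $q=\lfloor Kd/4\rfloor$. On each $J$, the weight $w$ and the factors from earlier clusters oscillate by an amount exponentially small in $q$. So we can replace $G(s,c_m(s))$ by $\bar G(s)$ with error $C2^{pd}e^{-\beta'q}$, where $\beta'>0$ does not depend on $K$. For large $K$ this is $O(e^{-d})$.

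Absorb $\bar G$ into $w$ and repeat with the preceding cluster; the new weight has H\"older constant $C2^{pd}$, so the same error bound applies. The stationary moment factorises into the same product, with error $O(\theta^{Kd})$. Finally, $d\ge m_1K^{-p}$.
\end{proof}

We need two facts about the stationary process. First, by the factorisation above, its joint cumulants decay exponentially in the largest gap. They are therefore summable when one time is fixed. Second,
\[
\sigma^2(s)=\sum_{k\in\mathbb Z}(-1)^k\,\E_s[\xi_0\xi_{|k|}]
\]
is H\"older continuous and positive. It is H\"older because the $k$th term changes by at most $C\min(\theta^{|k|},2^{|k|}|s-s'|^{1/2})$ between $s$ and $s'$.

For positivity we use Gordin's decomposition. On the core let $\tilde Pg=P(\rho g)/\rho$ and $g=\sum_{k\ge1}(-1)^{k-1}\tilde P^k\varphi\in BV$. Then $\chi=\varphi-g-g\circ T$ satisfies $\tilde P\chi=0$. Alternating Birkhoff sums of $g+g\circ T$ telescope, so $\sigma^2=\E_s\chi^2$. If $\chi=0$ almost everywhere, averaging the one-sided limits at $p_+$ and at $p_-$ gives $\varphi(p_+)=\varphi(p_-)$. This is false.

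\subsection{Proof of Proposition \ref{typical}}
(i) Apply Lemma \ref{equi} to a Lipschitz bump function, with $m=k$ and $q=\lfloor k/4\rfloor$. It shows that $\{s:|c_k(s)|\le k^{-2}\}$ has measure $O(k^{-2})$. Use the Borel--Cantelli lemma, and discard the countably many slopes for which $0$ is periodic.

(ii) Lemma \ref{moments} and the summability of cumulants give, for $|z|=1$,
\[
\int_\Sigma\Big|\sum_{\sqrt L\le m\le L}b_mz^m\Big|^{2p}ds\le C_pL^p .
\]
Apply Markov's inequality, with $p$ large, at $L^2$ equally spaced points of the circle. By Borel--Cantelli, $\sup_{|z|=1}|\sum_{m\le L}b_mz^m|\le CL^{1/2+\eta}$ for almost every $s$. Now (ii) follows from \eqref{an} and the exponential decay of $\gamma_k$.

(iii) \emph{Step 1: sign changes.} Put $\Gamma(z)=\sum_{m\ge1}b_mz^m$. We claim that for almost every $s$, every $\eta'>0$ and all large $n$,
\begin{equation}\label{signs}
\text{$\Gamma(-x)$ takes values $\ge\sqrt n$ and $\le-\sqrt n$ in the range } n^{-1-\eta'}\le1-x\le n^{-1}.
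\end{equation}
Let $x_j=1-2^{-j}$ and $Y_j=2^{-j/2}\sum_{m\ge2^{j/4}}(-x_j)^mb_m$. If $b_m$ is replaced by $\xi_m$, these sums have mean zero, variances $\sigma^2/2+O(2^{-j/2})$, and covariances $O(2^{-|i-j|/2})$. The joint cumulant of $(Y_i,Y_i,Y_j,Y_j)$ is then $O(2^{-(i+j)/2})$.

Fix a small $\eta''>0$, and let $\langle\cdot\rangle$ be the average over $j_0\le j\le(1+\eta'')j_0$. Apply Lemma \ref{moments} with $w=1$ and $w=\sigma^2$. Its errors total at most $C2^{4j_0}\exp(-\beta2^{j_0/4})$, so
\[
\int_\Sigma\langle Y\rangle^2\le \frac C{j_0},\qquad \int_\Sigma\Big(\langle Y^2\rangle-\frac{\sigma^2}2\Big)^2\le \frac C{j_0},\qquad \int_\Sigma\langle Y^4\rangle\le C .
\]
Outside a set of measure $O(j_0^{-1/4})$ we thus have $|\langle Y\rangle|\le j_0^{-1/4}$, $\langle Y^2\rangle\ge c$ and $\langle Y^4\rangle\le j_0^{1/4}$. H\"older's inequality gives $\langle|Y|\rangle\ge cj_0^{-1/8}$. Hence some $Y_j$ is at least $cj_0^{-1/8}$ and another is at most $-cj_0^{-1/8}$.

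The exceptional measures are summable along $j_0=\lceil(1+\eta'')^i\rceil$. Given $n$, choose such a $j_0$ between $(1+\eta'')\log_2n$ and $(1+\eta'')^3\log_2n$. Since $\Gamma(-x_j)=2^{j/2}Y_j+O(2^{j/4})$, we obtain \eqref{signs}.

\emph{Step 2: a zero of $D$.} Put $n_\pm=\kappa^{-2\mp\eta}$. By (ii) with a smaller exponent and Abel summation, $|D-1|\le1/2$ on $|z|\le1-1/n_-$ for small $\kappa$. By \eqref{an},
\[
\Psi(z)=-\Gamma(z)\sum_k\gamma_kz^{1-k}+O(1)\qquad(0.9\le|z|<1).
\]
The sum over $k$ tends to $-\Theta\neq0$ as $z\to-1$. By \eqref{signs} with $n=\lceil\kappa^{-2-\eta/2}\rceil$, $D$ is negative somewhere on $[-1+1/n_+,0]$. So it has a real zero $z_0$ in the required range.

\emph{Step 3: a good circle.} On the disc $\Omega=\{|z|<1-1/(8n_+)\}$ we have $|D|\le n_+$. By Jensen's formula, $D$ has $O(n_+\log n_+)$ zeros in $|z|\le1-1/(5n_+)$. So there is $r$ with $1/(4n_+)\le1-r\le1/(2n_+)$ such that the circle $|z|=r$ has distance at least $n_+^{-3}$ from all zeros.

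Let $\varrho$ be the pseudo-hyperbolic distance of $\Omega$. Dividing out the zeros $\zeta\in\Omega$ gives
\[
\log\frac{n_+}{|D(z)|}=\mathcal H(z)+\sum_\zeta\log\frac1{\varrho(z,\zeta)},
\]
with $\mathcal H\ge0$ harmonic. For $|z|=r$, let $z^*=(1-1/n_-)z/r$. Between $z$ and $z^*$, the function $\mathcal H$ and each function $1-\varrho(\cdot,\zeta)^2$ change by a factor of at most $Cn_+/n_-$, the exponential of the hyperbolic distance. We always have $\log(1/\varrho)\ge(1-\varrho^2)/2$. For $\varrho\ge n_+^{-3}/2$ we also have $\log(1/\varrho)\le C(1-\varrho^2)\log n_+$. Since $|D(z^*)|\ge1/2$, it follows that
\[
\log\frac{n_+}{|D(z)|}\le C\frac{n_+}{n_-}\log^2n_+ .
\]
The quantity $W$ is bounded by a constant times the $C^1$ norm of $1/D$ on the circle. Hence $W\le\exp(\kappa^{-3\eta})$. For $\delta=\exp(-\kappa^{-2-5\eta})$ we have $\delta^{(1-r)/4}\le\exp(-\kappa^{-4\eta}/16)$. Now \eqref{vartheta} gives (iii). \qed

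\section{The infinite system: proof of Theorem \ref{C}}\label{sec:inf}

Fix $s$ as in Proposition \ref{typical}. Since $\eta$ is arbitrary, we may lose multiples of $\eta$ in the exponents, and we may work with $u_t$ in place of $h(t)-h_*$.

\subsection*{Upper bound}
Suppose $\delta_\infty=\limsup|u_t|>0$. Choose $L$ with $s^{-L-1}\le\delta_\infty<s^{-L}$; it is large because $\delta_\infty\le\kappa$. Approximate the initial density within $\delta_\infty$ in $L^1$ by a $BV$ density, and apply Lemma \ref{memory} with the same drive. For large $t$,
\[
u_t+\kappa\sum_{n\le L}a_nu_{t-n}=O(\kappa\delta_\infty\log L).
\]
Suppose that $\kappa L^{1/2+\eta}$ is smaller than a suitable constant. By (ii), the polynomial $\kappa\sum_{n\le L}a_nz^n$ has modulus at most $1/2$ on the unit circle. By Parseval and Cauchy--Schwarz, the coefficients of its $k$th power have $\ell^1$ norm at most $\sqrt{kL}\,2^{-k}$. Iterating the equation gives
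\[
\delta_\infty\le C\kappa\sqrt L\,(\log L)\,\delta_\infty<\delta_\infty,
\]
a contradiction. Hence $L\ge c\kappa^{-2+4\eta}$, which is the upper bound.

\subsection*{Lower bound}
Let $U$ be given by Lemma \ref{cover}. By exactness, some $\varphi\circ T^t$ is not affine on $U$. So there is a smooth $\psi$ supported in $U$, with $\int\psi=\int y\psi=0$, for which
\[
G(z)=\sum_{t\ge0}z^t\int\varphi\,P^t\psi
\]
is not identically zero. This function is holomorphic in $|z|<1/\theta$ and does not depend on $\kappa$. Take $\delta$ and $z_0$ from Proposition \ref{typical}(iii). Since $G$ vanishes at most to finite order at $-1$, we have $|G(z_0)|\ge\kappa^C$ for small $\kappa$.

The set $\mathcal F_{t_0}$ of initial densities with $|u_t|\le\delta$ for all $t\ge t_0$ is closed in $L^1$. By Baire's theorem it suffices to show that its interior is empty. Suppose not. Then its interior contains a $BV$ density $g$ that is bounded below on $X$. Let $v$ be the drive of $g$.

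For large $n$, Lemma \ref{cover} gives an interval $J\subset X$ that $T^v_{0,n}$ maps affinely onto $U$. Add to $g$ a small nonzero multiple of $\mathbf 1_J\cdot\psi\circ T^v_{0,n}$. The result is a density in $\mathcal F_{t_0}$. Let $u$ be its drive.

Before time $n$, the perturbation is an affine copy of $\psi$ supported on one side of $0$, where $\varphi$ is affine. It therefore does not affect the mean field. By induction, $u_t=v_t$ for $t<n$, and at time $n$ the perturbation is $\tau\psi$ for some $\tau\ne0$.

By Lemma \ref{resp}, $w_t=u_{n+t}-v_{n+t}$ satisfies the equation of Lemma \ref{cone} with
\[
q_t=-\kappa\tau\int\varphi\,P^u_{n,n+t}\psi .
\]
The bound \eqref{Ebound} holds because $n$ is large. Lemma \ref{LY} gives $\|q\|_r\le C\kappa|\tau|$ and $\|(P^u_{n,n+t}-P^t)\psi\|_1\le C\min(\theta^t,t\delta)$. Lemma \ref{cone} now yields
\[
\kappa^C\le|G(z_0)|\le C\delta^{1/2}+C\vartheta .
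\]
This is false for small $\kappa$. \qed

\section{The finite system escapes: proof of Theorem \ref{B}}\label{sec:fin}

We first need a coordinatewise variation bound, of the kind used by Keller \cite{K97,K00}.

\begin{lemma}\label{BVN}
For $\kappa\le\kappa_0(\Sigma)$ and every $N$, the system \eqref{model2} has an invariant probability density. Every such density $p$ satisfies $\sum_i|\partial_ip|(\R^N)\le CN$.
\end{lemma}

\begin{proof}
Let $\omega=\sqrt2$ on $(-\frac14,\frac14)$ and $\omega=1$ elsewhere. Put $\mathcal V(p)=\sum_i\int\omega(y_i)\,d|\partial_ip|$. The map $\Phi$ defined by \eqref{model2} is the fold $y\mapsto(|y_i|)_i$ followed by an affine map. The inverse of the linear part of that map is $-s^{-1}(\mathrm{Id}-\frac{\varepsilon}{N}\mathbf 1\mathbf 1^{\mathsf T})$.

After the fold, $|\partial_ip|$ is dominated by its push-forward plus a measure on $\{y_i=0\}$. By the one-dimensional trace inequality, the latter has mass at most $|\partial_ip|(\{|y_i|<\frac14\})+4\|p\|_1$.

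A point with $|y_i|<\frac14$ is mapped to a point whose $i$th coordinate has weight $1$. So mass of $|\partial_ip|$ in this region, counted together with the boundary term, receives the new weight $2=\sqrt2\,\omega(y_i)$. Mass elsewhere receives weight at most $\sqrt2=\sqrt2\,\omega(y_i)$. Including the affine map, we get
\[
\mathcal V(\Phi_*p)\le(\sqrt2/s+C\kappa)\,\mathcal V(p)+CN\|p\|_1 .
\]
For small $\kappa$ the coefficient is less than $1$. Existence follows by compactness of Ces\`aro averages. For an arbitrary invariant density, approximate it in $L^1$ by $BV$ densities, iterate, and use lower semicontinuity of the variation.
\end{proof}

For the rest of this section, fix $(s,\kappa)$ with $\kappa\le\kappa_0(\Sigma)$, and an escape level $\delta$ with its $z_0$ and $r$. Constants may depend on these, but not on $N$.

\begin{lemma}\label{H}
The continuous function $H=\sum_{t\ge0}z_0^t\,\varphi\circ T^t$ is not affine on any subinterval of the core.
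\end{lemma}

\begin{proof}
Suppose it is. The identity $H=\varphi+z_0H\circ T$ and exactness show that $H$ is piecewise affine on the core. Its one-sided slopes at the fixed point $1/(1+s)$ satisfy $A_\pm=1-sz_0A_\mp$. Since $|sz_0|>1$, they are equal. Their common value $A$ satisfies $A=1-sz_0A$, so $A\neq0$.

If $H$ has slope $A$ on an interval $J\subset[0,1]$, the identity shows that it has slope $A$ on $TJ$. Start near the fixed point and iterate. We reach an interval containing $0$ in its interior on which $H$ has slope $A$. But $H$ is even.
\end{proof}

\subsection{A rounded process}
We work under the following assumption, along some sequence $N\to\infty$:
\begin{equation}\label{hyp}
\text{$\mu_N$ is absolutely continuous and invariant, and }\Var_{\mu_N}(u_0)\to0 .
\end{equation}
Let $n=\lceil A\log N\rceil$, where $A$ is a large constant. We modify the stationary process on $0\le t\le2n$ in two ways.

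First, divide $X^N$ into cubes of side $|X|N^{-2}$. Choose a cube $Q$ with probability $\mu_N(Q)$, and then choose the initial point $y$ uniformly in $Q$. By Lemma \ref{BVN}, this changes the initial law by $O(1/N)$ in total variation.

Second, at each step round $u_t$ towards zero to a multiple of $\Delta=4^{-n}/N$. The map $\Phi$ is $2$-Lipschitz in the maximum norm, so this changes the orbit by $O(1/N)$ up to time $2n$.

From now on, $u_t$ and $\PP$ refer to the rounded process. Its drive belongs to a set of at most $\exp(C\log^2N)$ \emph{grid drives}.

Let $g_Q$ be the average of the uniform densities on the $N$ sides of $Q$. For large $A$, the density $P^v_{0,t}g_Q$ is regular for all $t\ge n/2$ and all drives $v$. Put
\[
F_t(v)=\int\varphi\,P^v_{0,t}g_Q,\qquad Z_t(y,v)=\frac1N\sum_i\varphi(T^v_{0,t}y_i)-F_t(v).
\]
Then
\begin{equation}\label{selfc}
u_t=-\kappa F_t(u)-\kappa Z_t(y,u)+O(\Delta).
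\end{equation}
Given $Q$, the $y_i$ are independent. Let $\nu=N^{-1/2}\log^2N$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ we have, for all grid drives $v,v'$ and all $t\le2n$,
\begin{equation}\label{conc}
|Z_t(y,v)|\le\nu,\qquad |Z_t(y,v)-Z_t(y,v')|\le\nu\sum_{j<t}2^{t-j}|v_j-v_j'| .
\end{equation}

Let $u^*$ be a limit point of the stationary means $\int u_0\,d\mu_N$. Along the corresponding subsequence, \eqref{hyp} gives $u_t\to u^*$ in probability on any window of fixed length. By Lemma \ref{LY}, $F_n(u)\to m_su^*$. Then \eqref{selfc} gives $u^*=-\kappa m_su^*$, so $u^*=0$. Hence the stationary means tend to zero. By stationarity and \eqref{close}, there are integers $k_N\to\infty$ such that, in probability,
\begin{equation}\label{quiet}
\max_{|t-n|\le k_N}|u_t|\to0,\qquad \|P^u_{0,n}g_Q-\rho\|_1\to0,\qquad u_{2n}\to0 .
\end{equation}

\begin{proposition}\label{escape}
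Under \eqref{hyp}, if $A$ is large enough,
\[
\limsup_{N}\ \PP\Big(\max_{n\le t\le2n}|u_t|>\delta\Big)>0 .
\]
\end{proposition}

\begin{proof}
Suppose that this probability tends to zero.

\emph{Step 1: moves that the mean field does not see.} Let $Y_i=y_i(n)$, and let $U$ be given by Lemma \ref{cover}. Let $S$ be the set of $i$ such that $y_i$ lies in a subinterval of the $i$th side of $Q$ that $T^u_{0,n}$ maps affinely onto $U$. Let $\mathcal D$ be the discrete data consisting of $Q$, the values $u_0,\dots,u_{n-1}$, the set $S$, and the signs of all $y_i(t)$ with $t<n$.

Given $\mathcal D$, for $i\in S$ and $t<n$, the number $\varphi(y_i(t))$ is an affine function of $Y_i\in U$. Its slope is $s^{t-n}\epsilon_i(t)$, where the vector $\epsilon_i\in\{\pm1\}^n$ is determined by $\mathcal D$.

Fix an integer $k$ with $k/2>1+A\log(k+1)$. A sum of $k$ of the vectors $\epsilon_i$ takes at most $(k+1)^n$ values. For large $N$, a set of at least $\sqrt N$ indices has more $k$-subsets than this, so two of them have the same sum. Removing their intersection gives disjoint sets $G^+,G^-$ with
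\[
1\le|G^+|=|G^-|\le k,\qquad \sum_{i\in G^+}\epsilon_i=\sum_{i\in G^-}\epsilon_i .
\]
By a fixed greedy rule depending only on $\mathcal D$, choose at least $(|S|-\sqrt N)/2k$ disjoint such \emph{groups} $G=G^+\cup G^-\subset S$. Put $e_G=\mathbf 1_{G^+}-\mathbf 1_{G^-}$.

Move $Y_G=(Y_i)_{i\in G}$ along the segment $\Lambda_G=(Y_G+\R e_G)\cap U^G$, and move the initial coordinates correspondingly. This leaves $\sum_i\varphi(y_i(t))$ unchanged for every $t<n$. So the moved trajectory is again an orbit of the rounded system, with the same data $\mathcal D$.

On each level set of $\mathcal D$ the map $y\mapsto Y$ is affine and injective. Thus $Y$ is uniformly distributed on a set that is invariant under these moves. Let $\mathcal G$ be the $\sigma$-algebra generated by $\mathcal D$ and by $Y$ modulo the span of the $e_G$. By Fubini's theorem, \emph{given $\mathcal G$, the $Y_G$ are independent and uniform on the segments $\Lambda_G$.}

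\emph{Step 2: many groups excite the unstable mode.} By Lemma \ref{H}, there are points $y_*\pm\tau$ in the interior of $U$ with
\[
H(y_*+\tau)+H(y_*-\tau)\ne2H(y_*).
\]
Call $G$ \emph{active} if $\Lambda_G$ passes within $\gamma$ of $(y_*,\dots,y_*)$ in the maximum norm. This property is $\mathcal G$-measurable. If $\gamma$ is a small constant, uniform continuity of $H$ shows that $\sum_{i\in G}H(Y_i)$ has conditional variance at least $c>0$ for every active group.

With probability $1-o(1)$ there are at least $cN$ active groups. To see this, fix $Q$ and a grid drive satisfying the smallness condition of Lemma \ref{cover}. Run the sites independently under this drive, and form the groups by the same rule. By that lemma, $|S|\ge cN$ except with probability $e^{-cN}$. Given $S$ and the signs, the $Y_i$, $i\in S$, are independent and uniform on $U$. So each group independently has all its coordinates within $\gamma$ of $y_*$ with probability at least $c$. The assertion thus fails with probability $O(e^{-cN})$ for each such drive. A union bound over the grid drives, together with \eqref{quiet}, proves it for the actual drive.

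\emph{Step 3: comparing samples.} Take three conditionally independent samples $y^1,y^2,y^3$ given $\mathcal G$. Each has the law of $y$, and their drives $u^1,u^2,u^3$ agree before time $n$. With probability $1-o(1)$, all three samples satisfy \eqref{conc} and their drives are bounded by $\delta$ on $[n-k_N,2n]$. The deterministic estimates below hold on this event.

Apply Lemma \ref{resp} from time $n$. We may assume that $\kappa_0\le1/4$ and $\kappa|K_{t,j}|\le1$. By \eqref{selfc} and \eqref{conc},
\[
|u^a_t-u^b_t|\le\nu+\sum_{n\le j<t}|u^a_j-u^b_j|,\qquad\text{so}\qquad |u^a_{n+t}-u^b_{n+t}|\le2^t\nu .
\]
Using \eqref{conc} again,
\begin{equation}\label{replace}
|Z_{n+t}(y^a,u^a)-Z_{n+t}(y^a,u^3)|\le\min(2\nu,4^t\nu^2).
\end{equation}
For $0\le t\le n$ put
\[
w_t=u^1_{n+t}-u^2_{n+t},\qquad \zeta_t=Z_{n+t}(y^1,u^3)-Z_{n+t}(y^2,u^3).
\]
For $t>n$ put $w_t=\zeta_t=0$ and $K_{t,j}=a_{t-j}$. Then $w$ satisfies the hypotheses of Lemma \ref{cone}, with a right-hand side $q$ such that
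\begin{equation}\label{qzeta}
\|q+\kappa\zeta\|_r=o(N^{-1/2}).
\end{equation}
Indeed, \eqref{replace} contributes $O(\nu^{1+c})$, the rounding contributes $O(\Delta)$, and the times $t>n$ contribute $O(nr^n)$. The last term is $o(N^{-1/2})$ for large $A$.

\emph{Step 4: the contradiction.} Condition on $\mathcal G$ and $y^3$. Then $N\zeta_t$ is a sum over the groups of independent, centred, bounded random variables. Hence $\E\|\zeta\|_r\le CN^{-1/2}$. Moreover,
\[
N\hat\zeta(z_0)=\sum_G\sum_{i\in G}\big(\tilde H(Y^1_i)-\tilde H(Y^2_i)\big),\qquad \tilde H=\sum_{t=0}^nz_0^t\,\varphi\circ T^{u^3}_{n,n+t}.
\]
By \eqref{quiet}, $\|\tilde H-H\|_\infty\to0$ in probability. By Step 2, with probability $1-o(1)$ this sum has conditional variance at least $cN$. Its conditional fourth moment is $O(N^2)$. The Paley--Zygmund inequality gives
\begin{equation}\label{PZ}
\PP\big(|\hat\zeta(z_0)|\ge cN^{-1/2}\big)\ge c .
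\end{equation}

On the other hand, Lemma \ref{cone} shows that $\sqrt N\|w\|_r$ and $\sqrt N\|Ew\|_r$ are bounded in probability. For any fixed $t_0$,
\[
|\widehat{Ew}(z_0)|\le\sum_{j<t\le t_0}|E_{t,j}||w_j|+(|z_0|/r)^{t_0}\|Ew\|_r .
\]
By Lemma \ref{resp} and \eqref{quiet}, each $E_{t,j}$ with fixed indices tends to zero in probability. Letting $N\to\infty$ and then $t_0\to\infty$, we see that $\sqrt N\hat q(z_0)=\kappa\sqrt N\widehat{Ew}(z_0)\to0$ in probability. This contradicts \eqref{qzeta} and \eqref{PZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{typical}, for almost every $s$ and all small $\kappa$ there is an escape level $\delta$. Suppose $(\log N)\Var_{\mu_N}(u_0)\to0$ along a sequence. Then \eqref{hyp} holds, and the stationary means tend to zero. Chebyshev's inequality for the stationary process, and a union bound over $n+1$ times, give $\PP(\max_{n\le t\le2n}|u_t|>\delta)\to0$. This contradicts Proposition \ref{escape}.
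\end{proof}

\section{No return: proof of Theorem \ref{A}}\label{sec:trap}

Call $s$ \emph{resonant} if the critical orbit lands on $\{p_+,p_-\}$ and there is $\alpha>0$ with $a_n=-\alpha(-1)^n$ for all large $n$.

\begin{lemma}
Resonant slopes are dense in $(\sqrt2,2)$.
\end{lemma}

\begin{proof}
Suppose $c_m=p_+$. For $j\ge m$ we then have $\varphi(c_j)=\text{const}+(-1)^{j-m}/(1+s^2)$. By Lemma \ref{jumps}, for large $n$,
\[
a_n=(-1)^{n+m}\,\Theta/(1+s^2).
\]
So $s$ is resonant when $(-1)^m\Theta<0$.

Take any $s_1$ for which $0$ is not periodic. Among such slopes, the series $\Theta/\gamma_1=\sum_k(-1)^k/(T^{k-1})'(1)$ is continuous at $s_1$. Hence the sign of $\Theta$ is constant on such slopes in a small interval around $s_1$.

Apply Lemma \ref{equi} on this interval, with $q=\lfloor m/4\rfloor$, to bump functions in the core on either side of $p_+$. For every large $m$, the function $c_m(s)-p_+(s)$ takes both signs, so it vanishes somewhere. Choose $m$ of the right parity.
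\end{proof}

Fix a resonant $s$ in the interior of $\Sigma$, and put $M=1/(\alpha\kappa)$.

\begin{lemma}\label{level}
There is $\Lambda\ge3$ such that $\delta=s^{-\Lambda M}$ is an escape level for all small $\kappa$.
\end{lemma}

\begin{proof}
With $q=1+1/M$, we have
\[
D(-z)=\frac{1-qz}{1-z}+\kappa\Pi(z)
\]
for a fixed polynomial $\Pi$. Take $r=1-1/(2M)$. On $|z|=r$, the function
\[
\frac{1-z}{1-qz}=\frac1q+\frac{1-1/q}{1-qz}
\]
has weighted coefficient norm at most $1+1/(M(qr-1))\le4$. For small $\kappa$, a Neumann series gives $W\le5$, and Rouch\'e's theorem gives a zero $z_0$ of $D$ in $|z|<r$. Also $|z_0|>0.9$, since $D=1+O(\kappa)$ on $|z|\le0.9$. By \eqref{vartheta}, $\vartheta\le Cs^{-\Lambda/8}$, which is less than $1/2$ for large $\Lambda$.
\end{proof}

Call a drive $(u_t)_{t\ge0}$ an \emph{$\eta$-orbit} if $|u_t+\kappa\int\varphi\,P^u_{0,t}\rho|\le\eta$ for all $t\ge0$.

\begin{proposition}\label{noreturn}
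Let $\kappa$ be small, $\delta=s^{-\Lambda M}$ and $\eta=\kappa s^{-(\Lambda+1)M}$. If an $\eta$-orbit has $|u_{t_1}|>\delta$, then $|u_t|\ge\delta/2$ for all $t\ge t_1$.
\end{proposition}

\begin{proof}
Put $v_t=(-1)^tu_t$, and $v_t=0$ for $t<0$. Let $L\in[M/2,(\Lambda+1)M]$ be an integer. By Lemma \ref{memory}, if $|v_j|\le s^{-L}$ for $t-BL\le j<t$, then
\begin{equation}\label{renewal}
\Big|v_t-\frac1M\sum_{n=1}^Lv_{t-n}\Big|\le Cs^{-L}\,\frac{\log M}M .
\end{equation}
Taking $L_0=\lfloor M-\sqrt M\rfloor$, we get by induction $|v_t|\le s^{-L_0}$ for all $t$.

\emph{Step 1: the limit equation.} For $\lambda\in[1,\Lambda]$ consider
\begin{equation}\label{delay}
V(\tau)=\int_0^\lambda V(\tau-x)\,dx .
\end{equation}
Its characteristic equation $\int_0^\lambda e^{-\zeta x}dx=1$ has exactly one real root $\mu(\lambda)$. This root is simple and increasing in $\lambda$, and $\mu(1)=0$.

There is no other root with $\operatorname{Re}\zeta\ge0$. Indeed, a nonzero root is a fixed point of $\zeta\mapsto1-e^{-\lambda\zeta}$. This map sends the closed right half-plane into the disc $|\zeta-1|\le1$, so the root lies in the open half-plane. By the Schwarz lemma there is at most one fixed point there, and by symmetry it is real. The roots with $\operatorname{Re}\zeta\ge-1$ are uniformly bounded. So by compactness there is $\beta>0$ such that, for all $\lambda\in[1,\Lambda]$, $\mu(\lambda)$ is the only root with $\operatorname{Re}\zeta\ge-2\beta$.

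It follows that a continuous solution of \eqref{delay} on a half-line $(-\infty,\tau^*]$ with $|V(\tau)|\le Ce^{\beta|\tau|}$ is a multiple of $e^{\mu(\lambda)\tau}$. To see this, differentiate to get $V'(\tau)=V(\tau)-V(\tau-\lambda)$, which adds one characteristic root at $0$. By the spectral decomposition for linear delay equations \cite[Ch.~7]{HV}, the state space is the sum of the two-dimensional generalised eigenspace for $0$ and $\mu$, and an invariant complement on which the solution operator has norm $O(e^{-2\beta\tau})$. The growth bound forces the component in the complement to vanish. So $V=A_1e^{\mu\tau}+A_2$ if $\lambda>1$, and $V=A_1+A_2\tau$ if $\lambda=1$. In both cases \eqref{delay} forces $A_2=0$.

\emph{Step 2: good times.} Fix $R$ with $e^{\beta R}\ge2$ and $e^{\mu(2)R}\ge2$. Call $t$ \emph{good} if
\[
|v_t|\ge\delta\qquad\text{and}\qquad|v_j|\le2e^{\beta(t-j)/M}|v_t|\quad\text{for all }j\le t .
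\]
For good $t$, put $\lambda_t=M^{-1}\log_s(1/|v_t|)\in[L_0/M,\Lambda]$, $\mu_t=\mu(\max(1,\lambda_t))$ and $t'=t+\lceil RM\rceil$. We claim that for large $M$, at every good time of every $\eta$-orbit,
\begin{equation}\label{profile}
\big|v_j/v_t-e^{\mu_t(j-t)/M}\big|\le\tfrac14\qquad(t\le j\le t').
\end{equation}

Otherwise, take counterexamples with $M\to\infty$, and let $j^*$ be the first time of failure. We may assume $\lambda_t\to\lambda\in[1,\Lambda]$ and $(j^*-t)/M\to\tau^*$. Put $V_M(\tau)=v_{t+\lfloor M\tau\rfloor}/v_t$.

On each bounded range of $\tau$ before the failure, $|V_M|$ is bounded by some constant $K$. Apply \eqref{renewal} with $L=\lfloor\log_s(1/(K|v_t|))\rfloor$, so that $L/M\to\lambda$. It shows that $V_M$ satisfies \eqref{delay} with a locally uniform error $o(1)$, up to and including the time of failure. In particular $V_M$ is locally within $o(1)$ of a uniformly Lipschitz function.

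A subsequence therefore converges locally uniformly to a solution on $(-\infty,\tau^*]$ with $V(0)=1$ and $|V(\tau)|\le2e^{\beta|\tau|}$ for $\tau\le0$. By Step 1, $V(\tau)=e^{\mu(\lambda)\tau}$. This contradicts the failure at $j^*$ and proves \eqref{profile}.

\emph{Step 3: induction.} If $t$ is good, then so is $t'$. Indeed, \eqref{profile} gives $|v_{t'}|\ge\frac34|v_t|$. If $\lambda_t\ge2$, it even gives $|v_{t'}|\ge|v_t|\ge\delta$. If $\lambda_t<2$, then $|v_{t'}|\ge\frac34s^{-2M}\ge\delta$. For $t\le j\le t'$, \eqref{profile} and $\mu_t\ge0$ give $|v_j|\le2|v_{t'}|$. For $j<t$, the required bound follows from $e^{\beta R}\ge2$.

The first time at which $|v_t|>\delta$ is good. By induction and \eqref{profile}, $|v_j|\ge\frac34\delta$ at all later times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix a resonant $s$ and a small $\kappa$, with $\delta$ and $\eta$ as above. The point $(s,\kappa)$ has an open neighbourhood on which the following hold:
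\begin{itemize}
\item $\delta$ is an escape level, by Lemma \ref{level} and openness;
\item the quantity $\kappa\int\varphi\,P^u_{0,t}\rho$ differs by less than $\eta/2$ from its value at $(s,\kappa)$, uniformly in $u$ and $t$, by \eqref{holder}.
\end{itemize}
Let $\mathcal O$ be the union of these neighbourhoods.

Suppose that $\liminf\MSD_N=0$ at a parameter in such a neighbourhood. Then \eqref{hyp} holds along a sequence. By \eqref{selfc}, \eqref{conc} and \eqref{quiet}, with probability $1-o(1)$ the sequence $(u_{n+t})_{0\le t\le n}$ is an initial segment of an $\eta$-orbit for $(s,\kappa)$; it can be continued by the exact recursion. Proposition \ref{noreturn} and \eqref{quiet} give
\[
\PP\Big(\max_{n\le t\le2n}|u_t|>\delta\Big)\le\PP(|u_{2n}|\ge\delta/2)+o(1)\longrightarrow0 .
\]
This contradicts Proposition \ref{escape}.
\end{proof}

\end{document}
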